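\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\sssec}{\subsubsection}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
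\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\title{Serre's mass formula for isolated singularities of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Serre's mass formula from totally ramified extensions of a local field to isolated singularities of regular arithmetic schemes of any dimension, weighted by the Swan conductors of their vanishing cycles. The mass is computed explicitly for ordinary multiple points and for every equisingularity type on an arithmetic surface. We also extend Hensel's bound on the different and Krasner's finiteness theorem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1978, J.-P. Serre found that the wildly ramified extensions of a local field, counted with the right weights, have the same total mass as the tame ones \cite{serre78}. In this paper we prove such a formula in every dimension, see Theorems \ref{A}, \ref{B} and \ref{C}.

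The proof combines a volume computation in the space of power series with the Deligne--Milnor formula. That formula is the case of isolated singularities in Bloch's conductor formula, and in mixed characteristic it is due to Beraldo and Pippi \cite{bp24,bp25}.

\subsection{The mass formula}

\sssec{}

Let $K$ be a non-archimedean local field of any characteristic, with ring of integers $A$, uniformizer $\pi$ and residue field $k=\mathbb F_q$ of characteristic $p$. Fix a prime $\ell\neq p$. For $d\ge1$, put
$$
\gamma_d:=\prod_{i=1}^d(1-q^{-i})=q^{-d^2}\,\#\GL_d(k).
$$

\sssec{}

For a separable totally ramified extension $L/K$ of degree $m$, with different of valuation $\mathsf d(L/K)$, set $c(L):=\mathsf d(L/K)-m+1$. Serre's formula is
\begin{equation}\label{serre}\tag{MF}
\sum_{L}\frac{q^{-c(L)}}{\#\Aut(L/K)}=1,
\end{equation}
where $L$ runs over the isomorphism classes of such extensions of degree $m$. When $K$ has characteristic zero, one has Hensel's bound $c(L)\le m\,v_K(m)$, and the sum is finite \cite{krasner}.

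\sssec{}

A \emph{germ of dimension $d$} is a complete regular local ring $(R,\m)$ of dimension $d\geq 1$, with a local homomorphism $A\to R$ which is bijective on residue fields. It has a presentation $R\simeq A[[x_1,\dots,x_d]]/(F)$. The partial derivatives of $F$ generate the Jacobian ideal $J\subseteq R$, and the \emph{Milnor number} $\mu(R)$ is the length of $R/J$.

We call $R$ an \emph{arithmetic singularity} if $0<\mu(R)<\infty$. These are the completed local rings of regular flat $A$-schemes of finite type at $k$-rational isolated non-smooth points. The \emph{multiplicity} of $R$ will mean that of its special fibre $R/\pi R$. For $d=1$ we get the rings of integers of the extensions $L\ne K$ above, and the multiplicity is the degree.

\sssec{}

The formula involves three invariants of an arithmetic singularity:
\begin{itemize}
\item the dimension $b(R)$ of its Galois representation $V(R)$ of $\ell$-adic vanishing cycles;
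\item the Swan conductor $\Sw(R)$ of $V(R)$;
\item the weight
$$
w(R):=q^{-\binom d2}\cdot\#\im\bigl(\Aut_A(R)\to\Aut_A(R/\m J)\bigr).
$$
\end{itemize}
We write $\dimtot(R):=b(R)+\Sw(R)$. The group $\Aut_A(R)$ is infinite for $d\ge2$, and $w(R)$ replaces its order. In multiplicity at least $3$, we will show that
\begin{equation}\label{wint}
w(R)=\#\im\bigl(\Aut_A(R)\to\Aut_A(R/J)\bigr).
\end{equation}
Thus $w(R)$ is then the order of the finite group through which the automorphisms act on the Jacobian algebra.

For $R=\cO_L$ we have $b(R)=m-1$ and $\Sw(R)=c(L)$. Also $w(R)=\#\Aut(L/K)$: if $x$ is a uniformizer of $L$ and $\sigma\neq1$, then $\sigma x-x$ divides the different, so $\sigma x - x\notin\m J$.

\sssec{}

Write $x=(x_1,\dots,x_d)$. An \emph{isolated hypersurface singularity} over $k$ is a ring $C=k[[x]]/(f)$, with $f$ of order at least $2$ and $k[[x]]/(f,\partial_1f,\dots,\partial_df)$ of finite length. Let $\vol(C)$ be the probability that a random $g\in k[[x]]$ satisfies $k[[x]]/(g)\simeq C$.

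\begin{mainthm}\label{A}
Let $C$ be an isolated hypersurface singularity over $k$ in $d$ variables. All arithmetic singularities with special fibre $C$, over all local fields with residue field $k$, have the same number $b(C)$ of vanishing cycles. For each such field,
$$
\sum_{R/\pi R\,\simeq\, C}\frac{q^{-\Sw(R)}}{w(R)}=\frac{q^{\,b(C)+d}}{\gamma_d}\,\vol(C)>0 .
$$
In particular, the left side does not depend on $K$. Over all arithmetic singularities of dimension $d$,
$$
\sum_R\frac{q^{-\dimtot(R)}}{w(R)}=\frac1{q\,\gamma_d}.
$$
\end{mainthm}

Here and below, sums run over isomorphism classes of $A$-algebras.

\subsection{Explicit masses and finiteness}

\sssec{}

Let $U_{m,d}(k)$ be the set of non-zero forms of degree $m$ in $d$ variables whose zero scheme in $\bP^{d-1}_k$ is smooth. The ring $k[[x]]/(f)$ is an \emph{ordinary $m$-fold point} if the initial form of $f$ lies in $U_{m,d}(k)$.

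\begin{mainthm}\label{B}
Let $m\ge2$ and $d\ge1$. Over the arithmetic singularities of dimension $d$ whose special fibre is an ordinary $m$-fold point,
$$
\sum_R\frac{q^{-\Sw(R)}}{w(R)}=q^{\kappa}\,\frac{\#U_{m,d}(k)}{\#\GL_d(k)},
\qquad \kappa:=(m-1)^d+d+d^2-\binom{m+d}{d}.
$$
\end{mainthm}

For $d=1$ the right side equals $1$, and we recover \eqref{serre}. For $m\geq3$, these singularities are wildly ramified exactly when $p$ divides $m$, see Remark \ref{wild}.

\sssec{}

For arithmetic surfaces we can treat every singularity. The equisingularity type $\fD$ of a singular reduced plane curve germ records the infinitely near points $Q$ of its embedded resolution, with their proximities and multiplicities $m_Q$, see Section \ref{types}. Let $r$ be its number of geometric branches.

\begin{mainthm}\label{C}
For every equisingularity type $\fD$, the recursion \eqref{recursion} defines a polynomial $N_{\fD}\in\bQ[t]$ depending only on $\fD$. Over the arithmetic singularities of dimension $2$ whose special fibre has type $\fD$,
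$$
\sum_R\frac{q^{-\Sw(R)}}{w(R)}=\frac{N_{\fD}(q)}{q^2-1}\;q^{\,5-2r+\sum_Q m_Q(m_Q-3)/2}.
$$
\end{mainthm}

So a single rational function of $q$ gives the mass for all $K$ and all $p$, whether the ramification is tame or wild. For the types $A_{2n}$, $D_4$, $E_6$ and $E_8$ it equals $1$, also when $p=2,3,5$.

\sssec{}

In characteristic zero, the sums above with weights $q^{-\Sw(R)}$ have finitely many terms.

\begin{mainthm}\label{D}
Let $K$ be a finite extension of $\bQ_p$ and let $e=v_K(p)$. Every arithmetic singularity $R$, with $b=b(R)$, satisfies
$$
\Sw(R)\le e\,b\,(\log_pb+3).
$$
For given $d$ and $b$, there are finitely many arithmetic singularities of dimension $d$ with $b$ vanishing cycles.
\end{mainthm}

The leading term is optimal, since $A[[x]]/(x^{p^n}-\pi)$ has $b=p^n-1$ and $\Sw=e\,n\,p^n$.

\begin{rmk}
The closest earlier results known to us are the following.
\begin{itemize}
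\item For $d=1$, the mass formula is due to Serre \cite{serre78}, and an exact count of extensions to Krasner \cite{krasner}. We follow the plan of Serre's argument with Eisenstein polynomials.
\item Bhargava \cite{bhargava}, Kedlaya \cite{kedlaya} and Wood--Yasuda \cite{woodyasuda} proved mass formulas for \'etale algebras and for Galois representations with finite image.
\item In relative dimension one, the conductor formula is due to Bloch \cite{bloch}. The $p$-adic densities of the Kodaira types of Weierstrass equations are computed in \cite{cremonasadek}.
\item Over $\mathbb C$, Kazarian \cite{kazarian} studied the stratification of a classifying space by types of function germs. The second identity in Theorem \ref{A} is an arithmetic relative of it. Equisingularity strata of plane curves are studied through Enriques diagrams in \cite{kleimanpiene} and through motivic measures in \cite{gorsky}.
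\item Our Newton lemma is a measure-theoretic form of Tougeron's implicit function theorem \cite{tougeron}, see also \cite{fisher}.
\item The estimate in Theorem \ref{D} follows the method used by Brumer and Kramer \cite{brumerkramer} for abelian varieties.
\end{itemize}
\end{rmk}

\subsection{Contents of this work}

\sssec{}

Serre considers the map sending a uniformizer of $L$ to its minimal polynomial. It has finite fibres, and its Jacobian determinant is given by the discriminant. In dimension $d\geq2$, the corresponding map goes between infinite-dimensional spaces and has infinite fibres.

Our substitute for the change of variables is Lemma \ref{newton}. It says that evaluating an equation of $R$ near one of its zeros carries the Haar measure of $(\m J)^{\oplus d}$ to that of $\m J^2$. Because $R$ is regular, $J$ is generated by a regular sequence, and the indices of both ideals are determined by $\mu(R)$. We deduce that the equations of $R$ have volume proportional to $q^{-\mu(R)}/w(R)$.

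\sssec{}

The Deligne--Milnor formula splits $\mu(R)$ as $b(R)+\Sw(R)$, and the first summand depends only on the special fibre. The mass formulas then reduce to volume computations over $k$. The same weights give the limiting distribution of the singularities of a random regular hypersurface over $A$, see Theorem \ref{random}.

\begin{rmk}
These theorems are applications of the Deligne--Milnor formula, and they are less deep than that formula. They fall short of the central problems that remain after \cite{bp25}. We prove nothing about the weight-monodromy conjecture, about independence of $\ell$ for the conductors of individual cohomology groups, or about the K\"unneth hypothesis in the trace formula of To\"en and Vezzosi \cite{tv}.
\end{rmk}

\subsection{Outline}

\begin{itemize}
\item Section \ref{sec:prelim} fixes the notation and states the two main results that we quote.
\item Section \ref{sec:volume} computes the volume of the set of equations of an arithmetic singularity.
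\item Section \ref{sec:b} shows that $b(R)$ is an invariant of the special fibre and evaluates it in two cases.
\item Section \ref{sec:curves} computes the volumes of the equisingularity strata of plane curves.
\item Section \ref{sec:proofs} proves Theorems \ref{A}--\ref{D} and treats random hypersurfaces.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

Every compact abelian group carries its Haar probability measure, denoted $\vol$. We put $P:=A[[x]]=A[[x_1,\dots,x_d]]$, with maximal ideal $\n=(\pi,x)$. The reduction of $F\in P$ modulo $\pi$ is written $\bar F$.

\subsection{Frames and Eisenstein series}

\begin{defn}
A series $F\in P$ is \emph{Eisenstein} if $F(0)$ is a uniformizer of $A$. Let $\cE\subset P$ be the set of Eisenstein series. For a germ $R$ of dimension $d$, set
$$
\cE_R:=\{F\in\cE:\ P/(F)\simeq R\text{ as $A$-algebras}\}.
$$
A \emph{frame} of $R$ is a tuple $y\in R^{\oplus d}$ which generates $\m$.
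\end{defn}

\sssec{}\label{frames}

If $F\in\cE$, then $(F,x)=\n$, so $P/(F)$ is a germ with frame $x$. Conversely, a frame $y$ of $R$ defines a surjection $P\to R$, $G\mapsto G(y)$. Its kernel is a prime of height one, so it has a generator $F^y$. Since $(F^y,x)=\n$, this generator is Eisenstein.

A surjection between regular local rings of equal dimension is bijective. Hence, for $G\in\cE$, the frames $y$ with $G(y)=0$ correspond to the isomorphisms $P/(G)\to R$. For $G\in\cE_R$, they form a torsor under $\Aut_A(R)$.

The set of all frames has volume $q^{-d}\gamma_d$ in $R^{\oplus d}$.

\sssec{}\label{mult}

The ideal $J=(\partial_1F^y(y),\dots,\partial_dF^y(y))$ is a Fitting ideal of the module of continuous differentials of $R$ over $A$. So it is independent of $y$ and stable under $\Aut_A(R)$.

Let $F\in\cE_R$, and suppose that $\bar F$ has finite order $m$. Then $m$ is the multiplicity of $R$, and $F\in\pi u+(x)^m$ for a unit $u$. It follows that
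$$
\pi\in\m^m,\qquad J\subseteq\m^{m-1}.
$$
Moreover, $\mu(R)>0$ if and only if $m\ge2$. If $\bar F=0$, then $J=0$ and $\mu(R)=\infty$.

\sssec{}

Let $R$ be an arithmetic singularity with $\mu=\mu(R)$. The $d$ generators of $J$ form a regular sequence. Thus $J/J^2$ and $J^2/J^3$ are free over $R/J$, of ranks $d$ and $\binom{d+1}2$. We obtain
\begin{equation}\label{indices}
[R:J]=q^{\mu},\qquad [R:\m J]=q^{\mu+d},\qquad [R:J^2]=q^{(d+1)\mu},\qquad [R:\m J^2]=q^{(d+1)\mu+\binom{d+1}2}.
\end{equation}

\subsection{Vanishing cycles}

\sssec{}

Let $R$ be an arithmetic singularity. Lemma \ref{determinacy} below shows that $\cE_R$ contains a polynomial. So $R$ is the completed local ring of a regular flat $A$-scheme $X$ of finite type, at a point $o$ outside which $X$ is smooth over $A$.

The stalk at $o$ of the complex of $\ell$-adic vanishing cycles is concentrated in degree $d-1$, see \cite[Expos\'e I]{sga7} and \cite{illusie}. Its cohomology in this degree is $V(R)$. Two choices of $(X,o)$ have isomorphic henselizations by Artin approximation \cite{artin}, so $V(R)$ is well defined up to isomorphism.

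\begin{thm}[Deligne--Milnor formula]\label{DM}
Every arithmetic singularity satisfies $\mu(R)=\dimtot(R)$.
\end{thm}

This is \cite[Expos\'e XVI]{sga7} in equal characteristic and \cite{bp24} in mixed characteristic; see also \cite{bp25}. It is stated there for an algebraically closed residue field. Passing to the completed maximal unramified extension of $A$ changes neither side.

\subsection{Hypersurfaces with prescribed jets}

\sssec{}

For a finite subscheme $Z$ of a projective space, we restrict a form of degree $n$ to $Z$ after dividing it, on each component, by the $n$-th power of a fixed invertible coordinate.

\begin{thm}[{\cite[Theorem 1.2]{poonen}}]\label{poonen}
Let $Y\subseteq\bP^s_k$ be smooth and projective of pure dimension $d$, let $Z\subset Y$ be a finite subscheme, and let $t\in H^0(Z,\cO_Z)$. Consider the forms of degree $n$ which restrict to $t$ and cut out a smooth subscheme of dimension $d-1$ on $Y\smallsetminus Z$. As $n\to\infty$, their proportion tends to
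$$
\frac{\zeta_{Y\smallsetminus Z}(d+1)^{-1}}{\#H^0(Z,\cO_Z)}>0 .
$$
\end{thm}

\section{The volume of an arithmetic singularity}\label{sec:volume}

In this section we compute $\vol(\cE_R)$. No \'etale cohomology is used.

\subsection{A measure-preserving Newton lemma}

\begin{lem}\label{newton}
Let $(B,\m)$ be a complete noetherian local $A$-algebra with residue field $k$. Let $G\in P$ and $y\in\m^{\oplus d}$, and assume that $J:=(\partial_1G(y),\dots,\partial_dG(y))$ is contained in $\m$. Take $\eps=1$; if $\bar G$ has order at least $3$, one may also take $\eps=0$. Then
$$
\theta:(\m^\eps J)^{\oplus d}\to\m^\eps J^2,\qquad \theta(a):=G(y+a)-G(y),
$$
is well defined and surjective, and it carries Haar measure to Haar measure.
\end{lem}

\begin{proof}
Put $\fa_n:=\m^nJ$ and $\fb_n:=\m^nJ^2$. We claim that, for $n\ge\eps$, $a\in\fa_\eps^{\oplus d}$ and $h\in\fa_n^{\oplus d}$,
\begin{equation}\label{linear}
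\theta(a+h)\equiv\theta(a)+\sum_i\partial_iG(y)\,h_i\pmod{\fb_{n+1}}.
\end{equation}
Expand $G(y+z)=\sum_\alpha c_\alpha z^\alpha$ with $c_\alpha\in B$. The two sides of \eqref{linear} differ by
$$
\sum_{|\alpha|\ge2}c_\alpha\bigl((a+h)^\alpha-a^\alpha\bigr),
$$
and the term of index $\alpha$ lies in the ideal $c_\alpha\,\fa_\eps^{|\alpha|-1}\fa_n$. For $\eps=1$, this ideal is contained in $\fb_{n+1}$. For $\eps=0$ the same holds: when $|\alpha|\ge3$ we use $J\subseteq\m$, and when $|\alpha|=2$ the assumption on $\bar G$ gives $c_\alpha\in\m$. This proves the claim.

By \eqref{linear}, the map $\theta$ takes values in $\fb_\eps$ and induces maps of finite sets
$$
\theta_n:(\fa_\eps/\fa_n)^{\oplus d}\to\fb_\eps/\fb_n .
$$
The linear map
$$
\lambda_n:(\fa_n/\fa_{n+1})^{\oplus d}\to\fb_n/\fb_{n+1},\qquad h\mapsto\sum_i\partial_iG(y)h_i,
$$
is surjective, because $J\fa_n=\fb_n$. Given $c\in\fb_\eps$, congruence \eqref{linear} shows that each solution of $\theta_n(a)=c$ lifts to exactly $\#\ker\lambda_n$ solutions of $\theta_{n+1}(a)=c$. By induction, all fibres of $\theta_n$ have the same non-zero cardinality. This gives the assertion on measures, and surjectivity follows by compactness.
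\end{proof}

\subsection{Finite determinacy}

\begin{lem}\label{determinacy}
Let $R$ be an arithmetic singularity and let $N\ge2\mu(R)+1$. Let $G\in\cE$, and let $y$ be a frame with $G(y)\in\m^N$. Then the $\partial_iG(y)$ generate $J$, and there is a frame $y'\equiv y\pmod{\m J}$ with $G(y')=0$. In particular, $\cE_R$ is a union of cosets of $\n^N$.
\end{lem}

\begin{proof}
As $\m^{\mu(R)}\subseteq J\subseteq\m$, we have $\m^{N-1}\subseteq\m J$ and $\m^N\subseteq\m J^2$.

Write $G=uF^y+H$ with $H\in\n^N$. Comparing constant terms shows that $u$ is a unit. Since $\partial_iH\in\n^{N-1}$, we get
$$
\partial_iG(y)\equiv u(y)\,\partial_iF^y(y)\pmod{\m J}.
$$
By Nakayama's lemma, the $\partial_iG(y)$ generate $J$. Lemma \ref{newton} now provides $a\in(\m J)^{\oplus d}$ with $G(y+a)=0$. The tuple $y'=y+a$ is a frame because $\m J\subseteq\m^2$. The last assertion follows from Section \ref{frames}.
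\end{proof}

\begin{lem}\label{open}
Let $C=k[[x]]/(f)$ be an isolated hypersurface singularity. The set of $g\in k[[x]]$ with $k[[x]]/(g)\simeq C$ is open. In particular $\vol(C)>0$.
\end{lem}

\begin{proof}
It is enough to show that the set contains a neighbourhood of $f$. The ideal $J_C\subseteq\m_C$ generated by the $\partial_if$ contains a power of $\m_C$. So, if $g$ is close enough to $f$, then $g$ has the same order as $f$, the $\partial_ig$ generate $J_C$, and the image of $g$ in $C$ lies in $\m_CJ_C^2$.

Apply Lemma \ref{newton} to $B=C$ and a lift of $g$. We find $y\equiv x\pmod{\m_C^2}$ with $g(y)=0$ in $C$. Lifting $y$ gives an automorphism $\varphi$ of $k[[x]]$ with $\varphi(g)\in(f)$. The orders agree, so $\varphi(g)$ generates $(f)$.
\end{proof}

\subsection{The volume computation}

\begin{thm}\label{volume}
For every arithmetic singularity $R$ of dimension $d$,
$$
\vol(\cE_R)=(1-q^{-1})\,q^{-d}\,\gamma_d\;\frac{q^{-\mu(R)}}{w(R)}.
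$$
If $R$ has multiplicity at least $3$, then \eqref{wint} holds.
\end{thm}

\begin{proof}
Take $\eps=1$, or take $\eps=0$ if the multiplicity is at least $3$. In either case $\m^\eps J\subseteq\m^2$, by Section \ref{mult}. Let $\Gamma_\eps$ be the image of $\Aut_A(R)$ in $\Aut_A(R/\m^\eps J)$. Fix $N\ge2\mu(R)+1$. We compute in two ways the volume of
$$
W:=\{(y,G)\in R^{\oplus d}\times P:\ y\text{ is a frame},\ G\in\cE,\ G(y)\in\m^N\}.
$$

\sssec*{Step 1: fixing the frame}

For a frame $y$, the series $G$ with $G(y)\in\m^N$ form the ideal $(F^y)+\n^N$, which has index $[R:\m^N]$ in $P$. Taking constant terms maps this ideal onto $\pi A/\pi^2A$, so a proportion $1-q^{-1}$ of its elements are Eisenstein. Hence
$$
\vol(W)=\frac{(1-q^{-1})\,q^{-d}\gamma_d}{[R:\m^N]}.
$$

\sssec*{Step 2: fixing the series}

By Lemma \ref{determinacy}, the fibre $W_G$ of $W$ over $G$ is empty unless $G\in\cE_R$. Let $G\in\cE_R$, and choose a frame $y_0$ with $G(y_0)=0$.

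The frames at which $G$ vanishes are the $\sigma(y_0)$, for $\sigma\in\Aut_A(R)$. Two of them are congruent modulo $\m^\eps J$ exactly when the two automorphisms have the same image in $\Gamma_\eps$. So they meet exactly $\#\Gamma_\eps$ cosets of $(\m^\eps J)^{\oplus d}$. These cosets consist of frames, and they cover $W_G$ by Lemma \ref{determinacy}.

Apply Lemma \ref{newton} at a zero of $G$ in one of these cosets. It shows that $W_G$ occupies a proportion $[\m^\eps J^2:\m^N]^{-1}$ of the coset. Therefore
$$
\vol(W)=\vol(\cE_R)\cdot\frac{\#\Gamma_\eps}{[R:\m^\eps J]^d}\cdot\frac{[R:\m^\eps J^2]}{[R:\m^N]}.
$$

\sssec*{Step 3: comparison}

By \eqref{indices}, the ratio $[R:\m^\eps J^2]/[R:\m^\eps J]^d$ equals $q^{\mu(R)-\eps\binom d2}$. The two steps give
$$
\vol(\cE_R)\cdot q^{\mu(R)}\cdot q^{-\eps\binom d2}\,\#\Gamma_\eps=(1-q^{-1})\,q^{-d}\gamma_d .
$$
For $\eps=1$ this is the stated formula. When $\eps=0$ is also allowed, comparing the two identities gives $w(R)=\#\Gamma_0$, which is \eqref{wint}.
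\end{proof}

\subsection{Non-isolated singularities are negligible}

\begin{lem}\label{null}
The set of $F\in\cE$ with $\mu(P/(F))=\infty$ has measure zero.
\end{lem}

\begin{proof}
We first show that $k[[x]]/(\partial_1f,\dots,\partial_df)$ has finite length for almost all $f\in k[[x]]$. We decouple the derivatives as in \cite{poonen}. If $f_0,g_1,\dots,g_d$ are independent random series, then $f=f_0+\sum_ix_ig_i^p$ is distributed by Haar measure, and
$$
\partial_if=\partial_if_0+g_i^p .
$$
Fix $f_0,g_1,\dots,g_{i-1}$. Let $\mathfrak p$ be a minimal prime over $(\partial_1f,\dots,\partial_{i-1}f)$ which is not the maximal ideal. The $g_i$ with $\partial_if\in\mathfrak p$ form the empty set or a coset of $\mathfrak p$. This set is null, as $\mathfrak p$ has infinite index. By induction on $i$, the zero scheme of $\partial_1f,\dots,\partial_if$ almost surely has dimension at most $d-i$.

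Thus $B:=P/(\partial_1F,\dots,\partial_dF)$ is a finite $A$-module for almost all $F$. It does not depend on $F(0)$. The quotient $B/FB$ has finite length unless $-F(0)$ is an eigenvalue of multiplication by $F-F(0)$ on $B\otimes_AK$. Once the other coefficients are fixed, this excludes finitely many values of $F(0)$. We conclude by Fubini's theorem.
\end{proof}

\section{The number of vanishing cycles}\label{sec:b}

Here we read off $b(R)$ from the Euler characteristic of a projective hypersurface over $k$.

\subsection{Independence of the lifting}

\sssec{}\label{global}

Let $R$ be an arithmetic singularity, let $F\in\cE_R$, and let $N\ge2\mu(R)+1$. By Theorem \ref{poonen}, there is a hypersurface $Y\subset\bP^d_k$ of some degree $n\ge N$ which is smooth outside the origin $o\in\mathbb A^d$, and whose affine equation is congruent to $\bar F$ modulo $(x)^N$.

Lift this equation to one that is congruent to $F$ modulo $(x)^N$. We get a flat hypersurface $X\subset\bP^d_A$, and $\widehat\cO_{X,o}\simeq R$ by Lemma \ref{determinacy}. The non-smooth locus of $X$ is proper over $A$, its only closed point is $o$, and it has finite length there. So $X\smallsetminus\{o\}$ is smooth over $A$.

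The long exact sequence of vanishing cycles gives an equality of virtual Galois representations
\begin{equation}\label{virtual}
(-1)^{d-1}[V(R)]=[H^*(X_{\bar K},\bQ_\ell)]-[H^*(Y_{\bar k},\bQ_\ell)].
\end{equation}
Let $\chi_{n,d}$ be the Euler characteristic of a smooth hypersurface of degree $n$ in $\bP^d$. It is the same over every algebraically closed field. Taking dimensions, we find
\begin{equation}\label{euler}
(-1)^{d-1}b(R)=\chi_{n,d}-\chi(Y_{\bar k}).
\end{equation}

\begin{lem}\label{bC}
Let $R$ and $R'$ be arithmetic singularities over two local fields with residue field $k$. If their special fibres are isomorphic over $k$, then $b(R)=b(R')$.
\end{lem}

\begin{proof}
Identify both special fibres with $k[[x]]/(f)$. Any lift of $x$ to $R$ is a frame, because $\pi\in\m^2$. After multiplication by a unit, the corresponding Eisenstein series reduces to $f$. The same applies to $R'$. For $N$ large, one hypersurface $Y$ therefore serves for both in \eqref{euler}.
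\end{proof}

\subsection{Two computations}

\begin{lem}\label{bordinary}
If $R/\pi R$ is an ordinary $m$-fold point, then $b(R)=(m-1)^d$.
\end{lem}

\begin{proof}
For $d=1$ this is clear, so let $d\geq 2$. Choose $Y$ as in Section \ref{global}, with $N>m$. Lift its equation to the Witt ring $W(k)$ without introducing terms of degree less than $m$, and blow up $\bP^d_{W(k)}$ along the origin.

The strict transform of the lifted hypersurface is proper and flat with smooth special fibre. So is its intersection with the exceptional divisor. Both are therefore smooth over $W(k)$, and their fibres have constant Euler characteristic.

It follows that $\chi(Y_{\bar k})$ is the Euler characteristic of a hypersurface of degree $n$ in characteristic zero whose only singularity is an ordinary $m$-fold point. Such a point has Milnor number $(m-1)^d$, so this Euler characteristic is $\chi_{n,d}+(-1)^d(m-1)^d$. Now apply \eqref{euler}.
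\end{proof}

\begin{lem}\label{bcurve}
Let $d=2$. If $R/\pi R$ has $r$ geometric branches and delta invariant $\delta$, then $b(R)=2\delta-r+1$.
\end{lem}

\begin{proof}
This is well known, and we deduce it from \eqref{euler}. If $\widetilde Y$ is the normalization of $Y_{\bar k}$, then
$$
\chi(Y_{\bar k})=2\chi(\cO_{\widetilde Y})-(r-1)=2\chi(\cO_Y)+2\delta-r+1=\chi_{n,2}+2\delta-r+1.\qedhere
$$
\end{proof}

\section{Equisingularity strata of plane curves}\label{sec:curves}

In this section $d=2$. We compute the probability that a series over $k$ has a given equisingularity type. Only blow-ups of points are involved, so the characteristic plays no role.

\subsection{Types and configurations}\label{types}

\sssec{}

Consider the points infinitely near to the origin of $\Spec\bar k[[x_1,x_2]]$, the origin included. A point $Q'$ is \emph{proximate} to $Q$ if it lies on the exceptional curve of the blow-up of $Q$, or on a strict transform of that curve. A point is \emph{free} if it is proximate to exactly one point, and \emph{satellite} if it is proximate to two.

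\sssec{}

Let $f$ be reduced of order at least $2$, and let $m_Q$ be the multiplicity of its strict transform at $Q$. The \emph{cluster} of $f$ consists of the points on the curve which are satellite or have $m_Q\geq2$, together with all points preceding them. It is finite. The \emph{equisingularity type} $\fD$ of $f$ is the isomorphism class of this set, with its partial order, proximities and multiplicities.

\sssec{}\label{resolution}

Blowing up the cluster gives a regular surface $Z$. Its reduced exceptional divisor $E$ is a tree of projective lines $E_Q$. Let $E_Q^*$ be the total transform on $Z$ of the exceptional curve created at $Q$, and put $D:=\sum_Qm_QE_Q^*$.

The divisor of $f$ on $Z$ is the sum of $D$ and the strict transform. The latter consists of $r$ disjoint regular branches, which meet $E$ transversally at smooth points. The number of branches meeting $E_Q$ is
$$
\rho_Q:=-D\cdot E_Q=m_Q-\sum_{Q'}m_{Q'},
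$$
where $Q'$ runs over the points of the cluster proximate to $Q$.

We use two classical formulas, valid in every characteristic. Noether's formula gives $\delta=\sum_Q\binom{m_Q}2$. The Hoskin--Deligne formula says that, whenever all $\rho_Q$ are non-negative, the ideal $I:=H^0(Z,\cO(-D))$ has colength
$$
h:=\sum_Q\binom{m_Q+1}2,
$$
see \cite[Expos\'e X]{sga7} and \cite{lipman}.

\begin{defn}
A \emph{configuration of type $\fD$ over $k$} consists of
\begin{itemize}
\item a Galois-stable finite set of infinitely near points, closed under taking predecessors and equipped with Galois-invariant multiplicities, which is isomorphic to $\fD$;
\item a Galois-stable set $T$ of smooth points of the resulting divisor $E$, with exactly $\rho_Q$ points on each $E_Q$.
\end{itemize}
\end{defn}

A series over $k$ of type $\fD$ determines a configuration, in which $T$ is the intersection of its strict transform with $E$.

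\begin{lem}\label{count}
The number of configurations of type $\fD$ over $\mathbb F_q$ is $N_\fD(q)$, for a polynomial $N_\fD\in\bQ[t]$ depending only on $\fD$.
\end{lem}

\begin{proof}
Add the points of $T$ to the diagram as marked free leaves. For a vertex $Q$, suppose that $Q$ and its predecessors have been placed at $\mathbb F_q$-rational points. Let $N_Q(q)$ be the number of Galois-stable realizations of the part of the diagram above $Q$. For a marked leaf, $N_Q=1$. We argue by induction from the leaves.

Suppose that $Q$ is proximate to $s$ points, so $s\in\{0,1,2\}$. The exceptional line created at $Q$ contains $s$ satellite points, one for each of these predecessors, and they are rational. So the position of each satellite successor of $Q$ is forced.

The free successors lie on $\bP^1$ minus $s$ rational points. The number $\nu_{s,i}(q)$ of closed points of degree $i$ on this curve is a polynomial in $q$, by M\"obius inversion. Group the free successors according to the isomorphism class of the diagram starting at them, including multiplicities, markings and proximities to $Q$. Say that the class $j$ has $n_j$ members, and let $Q_j$ be one of them.

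A realization assigns a class to finitely many closed points, with total degree $n_j$ for the class $j$. It then realizes the corresponding diagram over the residue field of each of these points. Hence
\begin{equation}\label{recursion}
N_Q(q)=\prod_{Q'}N_{Q'}(q)\cdot\Bigl[\prod_jt_j^{n_j}\Bigr]\ \prod_{i\ge1}\Bigl(1+\sum_jN_{Q_j}(q^i)\,t_j^i\Bigr)^{\nu_{s,i}(q)} .
\end{equation}
Here $Q'$ runs over the immediate satellite successors of $Q$, and the brackets denote extraction of a coefficient. The right side is a polynomial in $q$. We take $N_\fD:=N_Q$ for $Q$ the origin.
\end{proof}

\subsection{The volume of a stratum}

\begin{lem}\label{stratum}
The series in $k[[x_1,x_2]]$ of type $\fD$ form an open set of volume $N_\fD(q)\,(q-1)\,q^{-r-1-h}$.
\end{lem}

\begin{proof}
Fix a configuration. Since it is Galois-stable, $Z$, $E$, $D$ and $I$ are defined over $k$. The line bundle $\mathcal L:=\cO(-D)|_E$ has degree $\rho_Q\ge0$ on $E_Q$. As $E_{\bar k}$ is a tree of projective lines, $H^0(E,\mathcal L)$ has dimension $r+1$. Moreover, every set $T'$ of smooth points with $\rho_Q$ points on each $E_Q$ is the zero scheme of a section over $\bar k$, unique up to a scalar.

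\sssec*{Step 1: the restriction $I\to H^0(E,\mathcal L)$ is surjective}

We may work over $\bar k$. Given $T'$ as above, choose a regular curve germ on $Z$ transversal to $E$ at each point of $T'$. Let $g\in\bar k[[x_1,x_2]]$ be an equation of the union of their images.

The exceptional part $D'$ of the divisor of $g$ on $Z$ satisfies $D'\cdot E_Q=-\rho_Q$ for all $Q$. The intersection form is non-degenerate, so $D'=D$. Thus $g\in I$, and its restriction has zero scheme $T'$.

The sets $T'$ form a family of dimension $r$. So the image of $I$ contains a subset of dimension $r+1$, and it is the whole space.

\sssec*{Step 2: the series with the given configuration}

Such a series lies in $I$, and its restriction has zero scheme $T$.

Conversely, let $g\in I$ restrict to a section with zero scheme $T$. Its divisor on $Z$ is $D$ plus a divisor with no exceptional component, which meets $E$ in the reduced scheme $T$. Hence $g$ is reduced and has multiplicity $m_Q$ at each $Q$. All other infinitely near points on $g$ are free of multiplicity one. Since the maximal points of $\fD$ are satellite or multiple, the cluster of $g$ is the given one.

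\sssec*{Step 3: conclusion}

Exactly $q-1$ of the $q^{r+1}$ sections over $k$ have zero scheme $T$, and $I$ has volume $q^{-h}$. Each configuration therefore accounts for an open set of volume $(q-1)q^{-r-1-h}$. We conclude by Lemma \ref{count}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The mass formulas}

\begin{thm}\label{master}
Let $\Sigma\subseteq k[[x]]$ be a measurable set of series of order at least $2$. Assume that whether $f\in\Sigma$ depends only on the $k$-algebra $k[[x]]/(f)$. Over the arithmetic singularities whose special fibre is defined by an element of $\Sigma$,
$$
\sum_R\frac{q^{-\dimtot(R)}}{w(R)}=\frac{q^d}{\gamma_d}\,\vol(\Sigma).
$$
\end{thm}

\begin{proof}
Given $\bar F\in\Sigma$, the constant term $F(0)$ is uniformly distributed in $\pi A$. So the Eisenstein series with reduction in $\Sigma$ form a set of volume $(1-q^{-1})\vol(\Sigma)$.

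By Lemma \ref{null}, this set is the disjoint union of a null set and of the sets $\cE_R$ in question. These are open and non-empty, hence countably many. Sum their volumes using Theorem \ref{volume}, and replace $\mu(R)$ by $\dimtot(R)$ using Theorem \ref{DM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{master} to the set of equations of $C$, which is open by Lemma \ref{open}. Since $\vol(C)>0$, the sum is not empty. By Lemma \ref{bC}, all its terms have the same $b(R)=b(C)$. Multiplying by $q^{b(C)}$ gives the first identity. For the second, take $\Sigma=(x)^2$, which has volume $q^{-d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The series with initial form in $U_{m,d}(k)$ have volume $\#U_{m,d}(k)\,q^{-\binom{m+d}d}$. Apply Theorem \ref{master} to this set, and multiply by $q^{b(R)}=q^{(m-1)^d}$ (Lemma \ref{bordinary}). The formula follows from $\gamma_d=q^{-d^2}\#\GL_d(k)$.
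\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{bcurve} and Noether's formula, every $R$ in the sum has
$$
b(R)=b:=\sum_Qm_Q(m_Q-1)-r+1 .
$$
We have $\gamma_2=(q-1)(q^2-1)q^{-3}$. Theorem \ref{master} and Lemma \ref{stratum} give
$$
\sum_R\frac{q^{-\Sw(R)}}{w(R)}=\frac{q^{b+2}}{\gamma_2}\,N_\fD(q)\,(q-1)\,q^{-r-1-h}=\frac{N_\fD(q)}{q^2-1}\,q^{4+b-r-h}.
$$
Finally, $4+b-r-h=5-2r+\sum_Qm_Q(m_Q-3)/2$.
\end{proof}

\begin{cor}
Let $\fD$ be a type with one branch. Suppose that its cluster, which is a chain, has $\phi$ free points and $g$ maximal runs of satellite points. Then the sum in Theorem \ref{C} equals
$$
(q-1)^{g-1}\,q^{\,\phi-g+3+\sum_Qm_Q(m_Q-3)/2}.
$$
\end{cor}

\begin{proof}
There are $q+1$ positions for the first free point, $q$ for a free point following a free point, and $q-1$ for a free point following a satellite point. The chain ends with a satellite point, so there are also $q-1$ positions for the point of $T$. Hence $N_\fD(q)=(q+1)\,q^{\phi-g}(q-1)^g$.
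\end{proof}

\begin{example}
The types $A_{2n}$, $E_6$ and $E_8$ have multiplicities $(2,\dots,2,1,1)$, $(3,1,1,1)$ and $(3,2,1,1)$. They have $g=1$ and $\phi=n,1,1$ respectively, so each has mass $1$. For $D_4$ we have $N_\fD(q)=q^3-q$, and the mass is again $1$. The type of $x_2^3=x_1^7$ has multiplicities $(3,3,1,1,1)$ and mass $q$.
\end{example}

\begin{rmk}\label{wild}
Let $R/\pi R$ be an ordinary $m$-fold point with $m\ge3$ and initial form $f_m$. The generators of $J$ have images $\partial_if_m$ in $\m^{m-1}/\m^m$. So $\mu(R)\ge(m-1)^d$, with equality exactly when these forms are a regular sequence. If $p\nmid m$ they are one, by smoothness and Euler's relation. If $p\mid m$, then $\sum_ix_i\partial_if_m=0$ is a relation of too low a degree to be a Koszul relation. Hence $\Sw(R)>0$ if and only if $p\mid m$.
\end{rmk}

\subsection{Hensel's bound and Krasner's finiteness theorem}

\begin{proof}[Proof of Theorem \ref{D}]
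Put $V:=V(R)$. Note that $b\ge1$, since $\dimtot(R)=\mu(R)>0$.

\sssec*{Step 1: reduction to a $p$-group}

The wild inertia group acts on $V$ through a finite quotient. Choose a finite Galois extension $L/K$ whose wild inertia group acts trivially on $V$, and let $K'$ be the maximal tamely ramified subextension. Then the wild inertia group of $K$ acts on $V$ through the $p$-group $\Pi:=\operatorname{Gal}(L/K')$. Swan conductors depend only on the action of wild inertia, so the $\Pi$-module $V$ has Swan conductor $e(K'/K)\Sw(R)$ over $K'$.

By \cite{ochiai}, the alternating trace of an element of inertia on the cohomology of a smooth proper $K$-variety is an integer. It follows from \eqref{virtual} that the character of $\Pi$ on $V$ has integer values.

\sssec*{Step 2: the irreducible constituents}

Let $\psi$ be an absolutely irreducible constituent of this character. By Roquette's theorem \cite{roquette}, $\psi$ is induced from a character with the same field of values, which is inflated from a faithful irreducible character of a cyclic, dihedral, semidihedral or generalized quaternion subquotient. Hence $\psi$ is induced from a linear character $\lambda$ of a subgroup, with $[\bQ(\lambda):\bQ(\psi)]\le2$.

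Let $p^a$ be the index of this subgroup and $p^j$ the order of $\lambda$. All Galois conjugates of $\psi$ occur in $V$, so
$$
b\ \ge\ p^a\,[\bQ(\psi):\bQ]\ \ge\ \tfrac12\,p^a\,[\bQ(\lambda):\bQ]\ \ge\ p^{a+j-2}.
$$

Let $M$ be the fixed field of the subgroup. It is totally ramified of degree $p^a$ over $K'$, and $e_M:=v_M(p)=p^a\,e(K'/K)\,e$. A unit of $M$ of level greater than $e_M\bigl(j+\frac1{p-1}\bigr)$ is a $p^j$-th power. By local class field theory, $\Sw_M(\lambda)\le e_M(j+1)$. The induction formula for conductors and Hensel's bound for $M/K'$ (see \cite[Chapters III and VI]{serreLF}) give
$$
\Sw_{K'}(\psi)=\Sw_M(\lambda)+\mathsf d(M/K')-p^a+1\ \le\ e_M\,(a+j+1)\ \le\ \psi(1)\,e(K'/K)\,e\,(\log_pb+3).
$$
Summing over the constituents and dividing by $e(K'/K)$ proves the bound.

\sssec*{Step 3: finiteness}

By Theorem \ref{DM}, $\mu(R)$ is now bounded in terms of $b$ and $K$. By Lemma \ref{determinacy}, there is an $N$ such that each of the disjoint sets $\cE_R$ with $b(R)=b$ contains a coset of $\n^N$. The ring $P/\n^N$ is finite, so there are finitely many such $R$.
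\end{proof}

\subsection{Singularities of random arithmetic schemes}

We finish by showing that the terms of the mass formula are the frequencies with which singularities occur in projective families.

\sssec{}

Let $\mathcal Y\subseteq\bP^s_A$ be smooth and projective of pure relative dimension $d$, with special fibre $Y$. Choose a form $H$ of degree $n$ over $A$ at random, and let $X_H\subseteq\mathcal Y$ be its zero scheme.

For a closed point $z\in Y$, let $q_z$ be the cardinality of its residue field, and let $A_z$ be the unramified extension of $A$ with that residue field. Then $\widehat\cO_{\mathcal Y,z}$ is a power series ring in $d$ variables over $A_z$. Put
$$
c_z:=\frac{(1-q_z^{-1})\,q_z^{-d}}{1-q_z^{-d-1}}\,\prod_{i=1}^d(1-q_z^{-i}).
$$

\begin{thm}\label{random}
Let $S$ be a finite set of closed points of $Y$, and for each $z\in S$ let $R_z$ be an arithmetic singularity of dimension $d$ over $A_z$. Consider the event that $X_H$ is smooth of relative dimension $d-1$ outside $S$ and that $\widehat\cO_{X_H,z}\simeq R_z$ over $A_z$ for all $z\in S$. As $n\to\infty$, its probability tends to
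$$
\frac1{\zeta_Y(d+1)}\ \prod_{z\in S}c_z\,\frac{q_z^{-\dimtot(R_z)}}{w(R_z)} .
$$
The sum of these limits over all choices of $S$ and $(R_z)$ is $\zeta_Y(d+2)^{-1}$. This is the limit of the probability that $X_H$ is a regular divisor in $\mathcal Y$.
\end{thm}

\begin{proof}
For $N$ large, let $\mathcal Z\subset\mathcal Y$ be the finite subscheme defined by the $N$-th powers of the maximal ideals of the points of $S$. By Lemma \ref{determinacy} and properness, the event amounts to two conditions. First, $\bar H$ cuts out a smooth divisor on $Y\smallsetminus S$. Second, $H|_{\mathcal Z}$ lies in the image of $\prod_{z\in S}\cE_{R_z}$.

For large $n$, restriction of forms to $\mathcal Z$ is surjective. So, once $\bar H$ is fixed, $H|_{\mathcal Z}$ is uniformly distributed among the lifts of $\bar H|_{\mathcal Z\cap Y}$. By Theorem \ref{poonen}, the probability tends to
$$
\zeta_{Y\smallsetminus S}(d+1)^{-1}\prod_{z\in S}\vol(\cE_{R_z}).
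$$
Theorems \ref{volume} and \ref{DM} turn this into the stated expression.

By Lemma \ref{null}, we have $\sum_{R_z}\vol(\cE_{R_z})=q_z^{-d-1}(1-q_z^{-1})$. The sum of all the limits is therefore
$$
\prod_z\bigl(1-q_z^{-d-1}+q_z^{-d-1}(1-q_z^{-1})\bigr)=\zeta_Y(d+2)^{-1}.
$$
The events are disjoint, and each implies that $X_H$ is a regular divisor. So the lower limit of the probability of regularity is at least this number.

Conversely, if $X_H$ is a regular divisor, then a local equation of $X_H$ never lies in the square of the maximal ideal of $\cO_{\mathcal Y,z}$. For a finite set of points $z$ and large $n$, this condition has probability $\prod_z(1-q_z^{-d-2})$. Letting the finite set grow bounds the upper limit by $\zeta_Y(d+2)^{-1}$.
\end{proof}

\end{document}
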